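\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\re}{Re}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ad}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\lie}{\mathfrak t}

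\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Class field tower groups and class numbers of tori]{Finite generation of $\Sigma$-class field tower groups and class numbers of algebraic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shafarevich asked in 1962 whether Galois groups of number fields with restricted ramification are topologically finitely generated. We prove that this is so for the maximal prosolvable extension that is unramified, or tamely ramified at finitely many given primes, and whose degree involves only a given finite set $\Sigma$ of primes. The group is moreover finitely presented. In particular, a solvable $\Sigma$-group which is an unramified Galois group over $K$ is generated by at most $c(\Sigma)\log|\mathrm{disc}\,K|$ elements. To prove this, we show that the class number of an anisotropic torus with a solvable splitting field of bounded root discriminant grows at most exponentially with the dimension. The necessary lower bound for regulators comes from an interpolation determinant and the solution of Bourgain's slicing problem. All results are unconditional.
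\end{abstract}
\maketitle

\section{Introduction}
How many elements does it take to generate the Galois group of an unramified extension of a fixed number field $K$? A bound depending only on $K$ exists exactly when the unramified Galois group $\Gamma_K^{ur}=\pi_1(\operatorname{Spec}\OO_K)$ is topologically finitely generated. Whether it is so is the unramified case of a question raised by Shafarevich in 1962 \cite{Shafarevich}, and this case is still open (see \cite{Liu, SZ}). It is the basic finiteness question behind the unramified inverse Galois problem, which asks for the finite quotients of $\Gamma_K^{ur}$. Carlson and Schlank \cite{CS} used the cohomology ring of $\operatorname{Spec}\OO_K$ to exclude particular groups over particular fields. In this paper we bound the first cohomology with twisted coefficients, uniformly in the coefficients, and obtain a finiteness theorem valid over every number field. It applies to the following groups.

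\begin{definition}
Let $\Sigma$ be a finite set of prime numbers. A finite group is a $\Sigma$-group if all prime divisors of its order lie in $\Sigma$. A prosolvable $\Sigma$-group is an inverse limit of finite solvable $\Sigma$-groups. For a profinite group $\Gamma$ we write $\Gamma^\Sigma$ for its largest quotient of this kind, and $d(\Gamma)$ for the least number of topological generators of $\Gamma$.
\end{definition}

\noindent Thus $(\Gamma_K^{ur})^\Sigma$ is the Galois group of the $\Sigma$-class field tower of $K$, in which each field is the $\Sigma$-part of the narrow Hilbert class field of the preceding one. If $\Sigma=\{p\}$, the number of generators can be read off from the first step of the tower. With two primes the situation changes. A solvable group with cyclic abelianization may need any number of generators, and a new generator may become necessary at any height in the tower. What has to be proved is an inequality
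\begin{equation}\label{eq:goal}
\dim H^1(\Gamma_K^{ur},V)\le c\dim V
\end{equation}
for all irreducible representations $V$ of $(\Gamma_K^{ur})^\Sigma$ over $\FF_p$, $p\in\Sigma$, with $c$ independent of $V$. When $V$ is induced from a character, one can use Minkowski's bound for the class number of a subfield of the tower. But solvable groups have primitive representations of large dimension, such as Weil representations. For these the class number of a subfield also counts many representations other than $V$, and the resulting estimate involves the degree of that subfield in place of $\dim V$.

Our method is to isolate $V$ by means of an algebraic torus. We lift $V$ to a lattice $\Lambda$ and consider the torus $T$ with character group $\Lambda$. Ono's formula for the Tamagawa number of $T$ then reduces \eqref{eq:goal} to two estimates: an upper bound for the Artin $L$-value $L(1,\Lambda)$, and a lower bound for the regulator of $T$. Both must be exponential in $d=\dim T$, since a loss of $d^{\varepsilon d}$ would already destroy \eqref{eq:goal}. For the $L$-value, Artin's conjecture is not available, and we use the fact that $\chi\bar\chi$ is a sum of monomial characters whenever $\chi$ is a primitive character of a solvable group. For the regulator, we show that a dense lattice of units congruent to $1$ modulo a fixed power of $2$ would produce a non-zero algebraic integer too small for its divisibility. The slicing theorem of Klartag and Lehec \cite{KL} makes the constants in this argument independent of $d$.

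We state here the main special cases of our results. The general forms are Theorems \ref{thm:general} and \ref{thm:tame}. We write $D_K$ for the absolute value of the discriminant of $K$ and $\rd(K)=D_K^{1/[K:\QQ]}$.

\begin{theorem}\label{thm:unram}
Let $\Sigma$ be a finite set of primes. There is a constant $c(\Sigma)$ such that, for every number field $K$, the profinite group $(\Gamma_K^{ur})^\Sigma$ is finitely presented and
\[ d\bigl((\Gamma_K^{ur})^\Sigma\bigr)\le c(\Sigma)\log D_K. \]
In particular, for any two primes $p$ and $\ell$, the maximal pro-$\{p,\ell\}$ quotient of $\Gamma_K^{ur}$ is finitely presented.
\end{theorem}

The last assertion uses Burnside's theorem that $\{p,\ell\}$-groups are solvable. If $2\in\Sigma$, genus theory for quadratic fields shows that the bound is optimal up to a factor $O(\log\log D_K)$.

Harbater \cite{Harbater} conjectured that the Galois group of a tame extension of $\QQ$ is generated by $\log N+O(1)$ elements, where $N$ is the product of the ramified primes. For solvable $\Sigma$-groups we obtain this up to a constant factor.

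\begin{theorem}\label{thm:harbater}
Let $M/\QQ$ be a tamely ramified finite Galois extension whose group $G$ is a solvable $\Sigma$-group, and let $N$ be the product of the primes that ramify in $M$. Then $d(G)\le c(\Sigma)\log N$.
\end{theorem}

The estimate for tori behind these theorems does not involve $\Sigma$. Over $\QQ$ it reads as follows; see Proposition \ref{prop:key} for the general statement.

\begin{theorem}\label{thm:tori}
There is an absolute constant $C$ such that an anisotropic torus over $\QQ$ of dimension $d$, split by a solvable Galois extension $M/\QQ$, has class number at most $(2\rd(M))^{Cd}$.
\end{theorem}

\begin{remark}
We do not answer Shafarevich's question in full. Solvability is used in Proposition \ref{prop:lift} and Theorem \ref{thm:L}, and the finiteness of $\Sigma$ in Lemma \ref{lem:g}. Wild ramification is allowed in Theorem \ref{thm:general}, but only if the root discriminant stays bounded. The regulator bound, Theorem \ref{thm:reg}, needs none of these hypotheses.
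\end{remark}

The groups in Theorem \ref{thm:unram} are often infinite, by the theorem of Golod and Shafarevich \cite{GS}. The finiteness results previously available for $\Gamma_K^{ur}$ are weaker than finite generation, or concern smaller quotients. It has finitely many open subgroups of each index by Hermite's theorem, its maximal pronilpotent quotient is finitely generated by class field theory, and it is generated by finitely many conjugacy classes by work of Ihara \cite{Ihara}. Pollak \cite{Pollak} proved Harbater's conjecture for groups with a nilpotent subgroup of index at most $3$. Liu \cite{Liu} showed that finite generation of $\Gamma_K^{ur}$ would imply finite presentation. Shusterman and Zimmerman \cite{SZ}, building on work of Pagano and Shusterman, proved that both properties hold almost surely in the random model of Sawin and Wood \cite{SW}. As far as we know, Theorem \ref{thm:unram} is new for every $\Sigma$ with more than one element. For tori of fixed dimension, the product of the class number and the regulator was estimated by Tsimerman \cite{Tsimerman} and by Ullmo and Yafaev \cite{UY}. Theorem \ref{thm:reg} plays, for tori of growing dimension, the role that the exponential regulator bounds of Zimmert \cite{Zimmert} and of Friedman and Skoruppa \cite{FS} play for number fields.

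\subsection{Organization}
Section \ref{sec:groups} is group theory. It bounds the number of generators of a prosolvable $\Sigma$-group in terms of the cohomology of reductions of lattices. In Section \ref{sec:main} we state the arithmetic estimate for this cohomology, postpone its proof, and deduce the theorems above. Section \ref{sec:L} bounds Artin $L$-functions at $s=1$, and Section \ref{sec:reg} bounds regulators. In Section \ref{sec:class} we combine the two and prove the postponed estimate. Throughout, $C$ denotes a positive absolute constant, whose value may change from one occurrence to the next. The word unramified refers to finite primes only.

\section{Cohomological bounds for the number of generators}\label{sec:groups}
\noindent A lattice for a profinite group $\Gamma$ is a free $\ZZ$-module of finite rank on which $\Gamma$ acts through a finite quotient. The aim of this section is Corollary \ref{cor:criterion}. We begin with a counting argument due to Gasch\"utz \cite{Gaschutz}.

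\begin{lemma}\label{lem:gaschutz}
Let $G$ be a finite solvable group and $k\ge1$ an integer. Suppose that $\dim H^1(G,V)\le(k-1)\dim V$ for every prime $p$ dividing $|G|$ and every irreducible $\FF_p[G]$-module $V$. Then $d(G)\le k$.
\end{lemma}
\begin{proof}
We use induction on $|G|$. The hypothesis passes to quotients, because inflation is injective on $H^1$. Let $V$ be a minimal normal subgroup of $G$. It is an irreducible $\FF_p[G]$-module for some $p$, so $|Z^1(G,V)|\le|V|^k$. Fix $k$ generators of $G/V$. Each of the $|V|^k$ tuples lifting them generates either $G$ or a complement to $V$, and each complement contains exactly one such tuple. If there is a complement, the number of complements is $|Z^1(G/V,V)|$. This is less than $|Z^1(G,V)|$, since the projection $V\rtimes G/V\to V$ is a cocycle that is non-zero on $V$. In either case some tuple generates $G$.
\end{proof}

\begin{lemma}\label{lem:g}
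There is a constant $g(\Sigma)$ with the following property. If $p\in\Sigma$ and all prime divisors of $m$ lie in $\Sigma\setminus\{p\}$, then $\QQ(\zeta_m)$ has at most $g(\Sigma)$ primes above $p$.
\end{lemma}
\begin{proof}
The number of these primes is the index of $\langle p\rangle$ in $(\ZZ/m\ZZ)^\times$. It is therefore enough to show that $p$ generates an open subgroup of $\prod_{\ell\in\Sigma\setminus\{p\}}\ZZ_\ell^\times$. A positive power of $p$ lies in the open subgroup $\prod(1+2\ell\ZZ_\ell)\cong\prod\ZZ_\ell$, and none of its coordinates is trivial. The primes $\ell$ being distinct, the closed subgroup it generates is open.
\end{proof}

We use Isaacs' refinement of the Fong--Swan theorem \cite{Isaacs}: every irreducible $p$-Brauer character of a finite $p$-solvable group $G$ is the restriction to the $p$-regular elements of an ordinary irreducible character with values in $\QQ(\zeta_m)$, where $m$ is the prime-to-$p$ part of $|G|$.

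\begin{prop}\label{prop:lift}
Let $G$ be a finite solvable $\Sigma$-group, let $p\in\Sigma$ and let $V$ be an irreducible $\FF_p[G]$-module. There are a $G$-lattice $\Lambda$ and an integer $r\ge1$ such that $V^{\oplus r}$ is a direct summand of $\Lambda/p\Lambda$ and $\rk\Lambda\le g(\Sigma)\,r\dim V$.
\end{prop}
\begin{proof}
Fix a prime of $\overline\QQ$ above $p$, and let $V'$ be an irreducible constituent of $V\otimes\overline\FF_p$. Let $\chi$ be a lift of the Brauer character of $V'$ with values in $k=\QQ(\zeta_m)$, as above. Let $\pp$ be the prime of $k$ below the chosen prime, let $\epsilon\in k[G]$ be the central idempotent of $\chi$, and put $\Lambda=\epsilon\,\OO_k[G]$. This is a torsion-free $\OO_k$-algebra of rank $\chi(1)^2$, and $G$ acts on it by left multiplication.

The module $V'$ is the reduction of a representation with character $\chi$, so $\OO_k[G]$ acts on it through $\Lambda$. By Burnside's theorem the map
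\[ (\Lambda/\pp\Lambda)\otimes_{\OO_k/\pp}\overline\FF_p\longrightarrow\End(V') \]
is surjective, and it is bijective because the dimensions agree. Hence $\Lambda/\pp\Lambda$ embeds in a sum of copies of $V'$. As an $\FF_p[G]$-module, $V'$ is a sum of copies of $V$. It follows that $\Lambda/\pp\Lambda\cong V^{\oplus r}$ for some $r$. Finally, $p$ is unramified in $k$, so $\Lambda/p\Lambda=\bigoplus_{\pp'\mid p}\Lambda/\pp'\Lambda$. There are at most $g(\Sigma)$ summands, and they all have the same order.
\end{proof}

\begin{corollary}\label{cor:criterion}
Let $\Gamma$ be a prosolvable $\Sigma$-group. Suppose that
\[ \dim H^1(\Gamma,\Lambda/p\Lambda)\le c\,\rk\Lambda \]
for all $\Gamma$-lattices $\Lambda$ and all $p\in\Sigma$. Then $d(\Gamma)\le g(\Sigma)c+2$.
\end{corollary}
\begin{proof}
Let $G$ be a finite quotient of $\Gamma$, and let $V,\Lambda,r$ be as in Proposition \ref{prop:lift}. Then
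\[ r\dim H^1(G,V)\le\dim H^1(\Gamma,\Lambda/p\Lambda)\le c\,g(\Sigma)\,r\dim V. \]
Lemma \ref{lem:gaschutz} gives $d(G)\le g(\Sigma)c+2$. By compactness, $d(\Gamma)$ is the supremum of the numbers $d(G)$.
\end{proof}

\section{Finite generation and the unramified inverse Galois problem}\label{sec:main}
\noindent Let $K$ be a number field, let $S$ be a finite set of prime numbers, possibly empty, and let $N_S$ be their product. We write $K_S$ for the maximal extension of $K$ unramified outside the primes above $S$, and $\Gamma_{K,S}=\Gal(K_S/K)$. The Galois group of the maximal tamely ramified subextension is denoted by $\Gamma_{K,S}^{tame}$. The root discriminant of an infinite algebraic extension of $\QQ$ is the supremum of those of its finite subfields. For a Galois extension $M/K$ inside $K_S$ we put
\[ B(M/K,S)=[K:\QQ]\log\bigl(2N_S\rd(M)\bigr). \]

\begin{theorem}\label{thm:general}
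Let $M/K$ be a Galois extension inside $K_S$, possibly infinite, with $\rd(M)<\infty$. If $\Gal(M/K)$ is a prosolvable $\Sigma$-group, then
\[ d(\Gal(M/K))\le c(\Sigma)\,B(M/K,S), \]
where $c(\Sigma)$ depends only on $\Sigma$.
\end{theorem}

\begin{theorem}\label{thm:tame}
For every number field $K$ and all finite sets of primes $S$ and $\Sigma$, the group $\Gamma=(\Gamma_{K,S}^{tame})^\Sigma$ is finitely presented as a profinite group, and
\[ d(\Gamma)\le c(\Sigma)\log\bigl(D_KN_S^{[K:\QQ]}\bigr), \]
where $c(\Sigma)$ depends only on $\Sigma$.
\end{theorem}

Theorem \ref{thm:unram} is the case $S=\emptyset$ of Theorem \ref{thm:tame}, and Theorem \ref{thm:harbater} follows from the case $K=\QQ$. If $S$ and $\Sigma$ are disjoint, tameness is automatic, and the theorem applies to $(\Gamma_{K,S})^\Sigma$ itself.

Both theorems rest on the next proposition, which is proved in Section \ref{sec:class}. The class number of a torus $T$ over $K$ is the index in $T(\Ad_K)$ of the subgroup generated by $T(K)$, by $T(K\otimes\RR)$ and by the product of the maximal compact subgroups at the finite places.

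\begin{prop}\label{prop:key}
Let $M/K$ be a finite Galois extension inside $K_S$ with solvable group $G$, let $\Lambda$ be a $G$-lattice of rank $e$, and put $B=B(M/K,S)$.
\begin{enumerate}
\item For every prime $p$ we have $\dim H^1(\Gamma_{K,S},\Lambda/p\Lambda)\le CeB$.
\item If $\Lambda^G=0$, the torus over $K$ with character group $\Lambda$ has class number at most $\exp(CeB)$.
\end{enumerate}
\end{prop}

Theorem \ref{thm:tori} follows from (2) by taking for $S$ the set of primes ramified in $M$. Indeed, each such prime $\ell$ contributes at least $\ell^{1/2}$ to $\rd(M)$, so that $N_S\le\rd(M)^2$.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Put $\Gamma=\Gal(M/K)$, and let $\Lambda$ be a $\Gamma$-lattice. The action factors through $\Gal(M'/K)$ for a finite Galois subextension $M'$, and $\rd(M')\le\rd(M)$. Inflation embeds $H^1(\Gamma,\Lambda/p\Lambda)$ in $H^1(\Gamma_{K,S},\Lambda/p\Lambda)$. By Proposition \ref{prop:key}, Corollary \ref{cor:criterion} therefore applies with $c=C\,B(M/K,S)$. The additive constant is absorbed because $B(M/K,S)\ge\log2$.
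\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
Write $\Gamma=\Gal(M/K)$ and $n=[K:\QQ]$. Tameness gives $\rd(M)^n\le D_KN_S^n$. If $D_KN_S^n=1$ then $K=\QQ$, $S=\emptyset$ and $\Gamma$ is trivial. Otherwise $n\le C\log(D_KN_S^n)$ by Minkowski's bound, and the estimate for $d(\Gamma)$ follows from Theorem \ref{thm:general}.

For the relations we argue in the spirit of \cite{Liu}. By a theorem of Lubotzky \cite{Lubotzky}, a finitely generated profinite group $\Gamma$ is finitely presented if $\dim H^2(\Gamma,V)/\dim V$ is bounded as $V$ runs through its irreducible modules over all prime fields $\FF_p$. We may assume $p\in\Sigma$, as otherwise $H^2(\Gamma,V)=0$. We abbreviate $\dim H^i$ to $h^i$. Put $\Gamma'=\Gamma_{K,S\cup\Sigma}$, let $R$ be the kernel of $\Gamma'\to\Gamma$, and let $a=\dim\Hom_{\Gamma'}(R,V)$. Tate's global Euler characteristic formula \cite[I.5.1]{Milne} gives $h^2(\Gamma',V)\le h^1(\Gamma',V)$. Two applications of the five-term exact sequence then give
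\[ h^2(\Gamma,V)\le a+h^1(\Gamma',V)\le 2a+h^1(\Gamma,V)\le2a+d(\Gamma)\dim V. \]

It remains to bound $a$. For a prime $v$ of $K$ above $S\cup\Sigma$, let $G_v$ be the absolute Galois group of $K_v$, and let $R_v$ and $\Gamma_v$ be the kernel and image of $G_v\to\Gamma$. Suppose that $\varphi\in\Hom_{\Gamma'}(R,V)$ vanishes on every $R_v$. Its kernel defines an abelian $p$-extension of $M$ which is Galois over $K$ and has the same completions as $M$ above $S\cup\Sigma$. This extension of $K$ is tame and unramified outside $S$, so it equals $M$, and $\varphi=0$. Hence
\[ a\le\sum_v\dim\Hom_{G_v}(R_v,V)\le\sum_v\bigl(h^1(G_v,V)+h^2(\Gamma_v,V)\bigr). \]
Local duality and the local Euler characteristic formula give $h^1(G_v,V)\le(n+2)\dim V$. By tameness, $\Gamma_v$ is an extension of a procyclic group by a procyclic group. Every cohomology group of a procyclic group has dimension at most that of the coefficients, so the Hochschild--Serre spectral sequence gives $h^2(\Gamma_v,V)\le3\dim V$. As there are finitely many $v$, the ratio $a/\dim V$ is bounded.
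\end{proof}

\section{Artin $L$-functions of solvable extensions at $s=1$}\label{sec:L}
\noindent In this section we prove the following estimate. Its constant does not depend on the Galois group.

\begin{theorem}\label{thm:L}
Let $M/K$ be a finite Galois extension of number fields with solvable group $G$, and let $\chi$ be a non-trivial irreducible character of $G$. Then
\[ \log|L(1,\chi)|\le C\,\chi(1)\,[K:\QQ]\log(2\rd(M)). \]
\end{theorem}

Bounding an $L$-function at $s=1$ through its Rankin--Selberg square is a familiar device for automorphic forms, see for example \cite{Li}. For unconditional estimates of $L(1,\chi)$ when the group is fixed, see \cite{CLZ}. The fact that gives us access to the square belongs to the classical structure theory of solvable linear groups \cite{Suprunenko}, and we include a proof. Call a subgroup of $\PGL(V)$ primitive if $V$ has no decomposition as a direct sum of two or more non-zero subspaces permuted by the subgroup.

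\begin{lemma}\label{lem:primitive}
Let $V$ be a complex vector space of dimension $e$, and let $H\subset\PGL(V)$ be a primitive finite solvable subgroup. Then $\End(V)$ is a direct sum of lines that are permuted under conjugation by $H$, and $\log|H|\le Ce$.
\end{lemma}
\begin{proof}
We use induction on $e$, the case $e=1$ being clear. If $e>1$ then $H\ne1$, so $H$ has a non-trivial abelian normal subgroup $A$. Choose a lift $\hat a\in\End(V)$ of each $a\in A$. These lifts span a semisimple algebra $\mathcal R$, which is stable under $H$. The group $H$ permutes the primitive central idempotents of $\mathcal R$, so $\mathcal R$ is simple. Thus $V=V_1\otimes V_2$, where $\mathcal R=\End(V_1)$ and the commutant of $\mathcal R$ is $\End(V_2)$. Put $e_i=\dim V_i$.

Each $\hat a$ is an eigenvector for conjugation by $A$, and its eigencharacter depends multiplicatively on $a$. If this character is trivial, $\hat a$ is central in $\mathcal R$, hence scalar, and $a=1$. So the eigencharacters are distinct, $\mathcal R=\bigoplus_a\CC\hat a$, and $e_1^2=|A|>1$. The lines $\CC\hat a$ are permuted by $H$. The action of $H$ on $\End(V_2)$ defines a subgroup of $\PGL(V_2)$. This subgroup is primitive, since a decomposition of $V_2$ would give one of $V$. The first assertion now follows by induction from $\End(V)=\End(V_1)\otimes\End(V_2)$.

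An automorphism of $\mathcal R$ that preserves each line $\CC\hat a$ is given by a character of $A$. The image of $H$ in $\Aut(\mathcal R)$ therefore has order at most $|A|\,|\Aut A|\le|A|^{1+\log_2|A|}\le\exp(Ce_1)$. Since $H$ embeds in $\Aut(\mathcal R)\times\PGL(V_2)$, and $e_1+e_2\le e$ unless $e_2=1$, the second assertion follows with the same constant.
\end{proof}

For a character $\lambda$ of degree one, put $\delta(\lambda)=1$ if $\lambda$ is trivial and $\delta(\lambda)=0$ otherwise. We shall also use that the class number of a number field $F$ satisfies
\begin{equation}\label{eq:minkowski}
h_F\le \zeta_F(2)D_F\le2^{[F:\QQ]}D_F,
\end{equation}
because every ideal class contains an integral ideal of norm at most $D_F^{1/2}$.

\begin{lemma}\label{lem:hecke}
Let $M/F$ be a finite Galois extension, let $\lambda$ be a character of degree one of $\Gal(M/F)$ with conductor $\mathfrak f$, and put $b=[F:\QQ]\log(2\rd(M))$. Then $\log(D_F\Nm\mathfrak f)\le2b$, the order of $\lambda$ is at most $\exp(2b)$, and
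\[ -\re\frac{L'}{L}(\sigma,\lambda)\le\frac{\delta(\lambda)}{\sigma-1}+Cb\qquad(1<\sigma\le2). \]
\end{lemma}
\begin{proof}
Let $G_i$ be the ramification groups at a prime. The exponent of this prime in $\mathfrak f$ is at most $\sum_{G_i\ne1}|G_i|/|G_0|$. Its exponent in the discriminant of $M/F$ is $[M:F]\sum_i(|G_i|-1)/|G_0|$. Since $|G_i|\le2(|G_i|-1)$ when $G_i\ne1$, we get $D_F\Nm\mathfrak f\le\rd(M)^{2[F:\QQ]}$. By class field theory the order of $\lambda$ is at most $2^{[F:\QQ]}h_F\Nm\mathfrak f$, and \eqref{eq:minkowski} gives the second claim. For the third, the Hadamard factorization \cite[\S5]{LO} gives
\[ -\re\frac{L'}{L}(\sigma,\lambda)=\frac{\delta(\lambda)}{\sigma-1}+\frac12\log(D_F\Nm\mathfrak f)-\sum_\rho\re\frac1{\sigma-\rho}+O([F:\QQ]), \]
and every term of the sum over the non-trivial zeros $\rho$ is positive.
\end{proof}

Very close to $s=1$ we use a crude estimate. The treatment of the exceptional zero is the argument of Heilbronn and Stark \cite{Stark}.

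\begin{lemma}\label{lem:crude}
Let $M/K$ be a finite Galois extension with group $G$, and let $\chi$ be an irreducible character of $G$ with $\chi(1)>1$. Then
\[ \Bigl|\frac{L'}{L}(\sigma,\chi)\Bigr|\le C\,|G|^2(\log D_M)^2\qquad(1<\sigma\le2). \]
\end{lemma}
\begin{proof}
By \cite[Lemma 3]{Stark}, $\zeta_M$ has at most one zero $\beta$ with $|1-\beta|<(4\log D_M)^{-1}$, and this zero is real and simple. If it does not exist, the terms involving $\beta$ below are to be omitted. Let $\lambda$ be a character of a cyclic subgroup $\langle g\rangle$ of $G$. Then $\zeta_M$ is the product of the $L$-functions of the characters of $\langle g\rangle$, so every non-trivial zero of $L(s,\lambda)$ is a zero of $\zeta_M$. By \cite[Lemmas 5.4 and 5.6]{LO}, $L(s,\lambda)$ has $O(\log D_M)$ non-trivial zeros $\rho$ with $|\operatorname{Im}\rho|\le1$, and $L'/L(\sigma,\lambda)+\delta(\lambda)/(\sigma-1)$ equals the sum of $1/(\sigma-\rho)$ over these zeros, up to $O(\log D_M)$. Since $|\sigma-\rho|\ge|1-\rho|$, we obtain
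\[ \frac{L'}{L}(\sigma,\lambda)=\frac{\ord_1L(s,\lambda)}{\sigma-1}+\frac{\ord_\beta L(s,\lambda)}{\sigma-\beta}+O\bigl((\log D_M)^2\bigr). \]
Now use the identity
\[ \chi=\frac1{|G|}\sum_{g\in G}\chi(g)\sum_{\lambda\in\Hom(\langle g\rangle,\CC^\times)}\overline{\lambda(g)}\,\Ind_{\langle g\rangle}^G\lambda, \]
in which the absolute values of the coefficients have sum at most $|G|^2$. Logarithmic derivatives and orders of vanishing are linear in the character, and $\ord_1L(s,\chi)=0$. So it is enough to show that $\ord_\beta L(s,\chi)=0$.

Consider the virtual character $\theta=\sum_\psi\ord_\beta L(s,\psi)\,\psi$, where $\psi$ runs through the irreducible characters of $G$. In its restriction to $\langle g\rangle$, the character $\lambda$ has multiplicity $\ord_\beta L(s,\lambda)\ge0$. These multiplicities add up to $\ord_\beta\zeta_M=1$. Hence $\theta(1)=1$ and $|\theta(g)|=1$ for all $g$. So $\theta$ is an irreducible character of degree one, and $\chi$ does not occur in it.
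\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L}]
The character $\chi$ is induced from a non-trivial primitive character $\psi$ of a subgroup $\Gal(M/F)$. We have $L(s,\chi)=L(s,\psi)$ and $\chi(1)[K:\QQ]=\psi(1)[F:\QQ]$. Passing to a subfield does not increase the root discriminant. We may therefore assume that $\chi$ is primitive and faithful. Put $e=\chi(1)$ and $b=[K:\QQ]\log(2\rd(M))$, so that $b\ge\log2$. For a class function $f$ on $G$ let
\[ \Psi(\sigma,f)=\sum_\pp\sum_{k\ge1}f(\pp^k)\frac{\log\Nm\pp}{\Nm\pp^{k\sigma}}, \]
where $f(\pp^k)$ is the mean of $f$ on the coset of the inertia group given by the $k$th power of Frobenius. Then $\Psi(\sigma,\cdot)$ is a positive linear functional, equal to $-L'/L(\sigma,\cdot)$ on characters, and
\begin{equation}\label{eq:integral}
\log|L(1,\chi)|\le Ceb+\int_1^2\re\Psi(\sigma,\chi)\,d\sigma .
\end{equation}
If $e=1$, Lemma \ref{lem:hecke} completes the proof. Assume from now on that $e>1$.

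By Lemma \ref{lem:primitive} we can write $\chi\bar\chi=\sum_i\Ind_{H_i}^G\lambda_i$ with $\lambda_i$ of degree one. Here $\sum_i[G:H_i]=e^2$, and exactly one $\lambda_i$ is trivial, because $\chi$ is irreducible. Put $u=1/(\sigma-1)$. The Cauchy--Schwarz inequality and Lemma \ref{lem:hecke} give
\[ |\Psi(\sigma,\chi)|^2\le\Psi(\sigma,1)\,\Psi(\sigma,\chi\bar\chi)\le(u+Cb)(u+Ce^2b). \]
Hence $|\Psi(\sigma,\chi)|\le u+Ce\sqrt{bu}+Ceb$, and for $Y\ge1$ we get
\[ \int_{1+1/Y}^2|\Psi(\sigma,\chi)|\,d\sigma\le\log Y+Ceb. \]
Take $Y=|G|^2(\log D_M)^2$. By Lemma \ref{lem:crude} the integral over $[1,1+1/Y]$ is at most $C$. Since $\log D_M\le|G|b$, the theorem follows from \eqref{eq:integral} once we show that $\log|G|\le Ceb$.

Let $Z$ be the centre of $G$, which is the group of elements acting by scalars. Lemma \ref{lem:primitive} gives $\log|G/Z|\le Ce$. The kernel of the character $\det\chi$ on $Z$ has order at most $e$, so Lemma \ref{lem:hecke} gives $|Z|\le e\exp(2b)$. This proves the required bound.
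\end{proof}

\section{The regulator of an algebraic torus}\label{sec:reg}
\noindent The Galois groups in this section are arbitrary. Our input from convex geometry is the solution of the slicing problem.

\begin{theorem}[Klartag--Lehec {\cite[Theorem 1.2]{KL}}]\label{thm:slicing}
There is an absolute constant $\kappa\ge1$ with the following property. Let $P\subset\RR^w$ be a symmetric convex body of volume one, and suppose that $\int_P\langle x,y\rangle^2dy=a^2|x|^2$ for all $x\in\RR^w$. Then $a^2\le\kappa^2$.
\end{theorem}

\begin{definition}
Let $\Lambda$ be a lattice for a finite group $G$. An inner product on $\Lambda_\RR=\Lambda\otimes\RR$ is balanced if it is $G$-invariant, $\Lambda$ has covolume one, and $\Lambda$ has a fundamental domain $P$ with $\int_P\langle x,y\rangle^2dy\le\kappa^2|x|^2$ for all $x\in\Lambda_\RR$.
\end{definition}

For a balanced inner product, a positive semidefinite quadratic form $Q$ has mean at most $\kappa^2\tr Q$ on $P$.

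\begin{lemma}\label{lem:balanced}
Every $G$-lattice has a balanced inner product.
\end{lemma}
\begin{proof}
Let $P$ be the Voronoi cell of $\Lambda$ for any $G$-invariant inner product. It is a $G$-stable symmetric convex body and a fundamental domain. The form $x\mapsto\int_Px(y)^2dy$ on the dual of $\Lambda_\RR$ is positive definite and $G$-invariant. Give $\Lambda_\RR$ the dual inner product, scaled so that $P$ has volume one. Then Theorem \ref{thm:slicing} applies to $P$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $X$ be a full lattice in a real vector space, and let $Q$ be a positive semidefinite quadratic form with mean $m$ on a fundamental domain $P$ of $X$. Then for every vector $y$ there is a $v\in X$ with $Q(y-v)\le4m$.
\end{lemma}
\begin{proof}
For $z\in P$ let $z'\in P$ be congruent to $y-z$ modulo $X$. The map $z\mapsto z'$ preserves the measure, and $y-z-z'\in X$. The function $Q(z+z')\le2Q(z)+2Q(z')$ has mean at most $4m$.
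\end{proof}

A Euclidean lattice is called stable if it has covolume one and each of its non-zero subgroups has covolume at least one in the space it spans. The next lemma is due to Regev and Stephens-Davidowitz \cite{RS}, who derived it from what was then the slicing conjecture. We recall their proof.

\begin{lemma}\label{lem:stable}
A stable lattice of rank $w$ has covering radius at most $2\kappa\sqrt w$.
\end{lemma}
\begin{proof}
Let $m(X)$ be the mean of the squared distance to $X$ on $\RR^w/X$. By Lemma \ref{lem:cover}, applied to the Voronoi cell, it is enough to show that $m(X)\le\kappa^2w$ for stable $X$. We use induction on $w$. The stable lattices in $\RR^w$ form a compact set by Mahler's criterion, and $m$ is continuous. So we may assume that $X$ maximizes $m$ on this set.

Suppose that $X$ has a subgroup $X'$ of covolume one and of rank strictly between $0$ and $w$. Then $X'$ is primitive and stable, and the projection $X''$ of $X$ to the orthogonal complement of $X'$ is stable. The product of the Voronoi cells of $X'$ and $X''$ is a fundamental domain for $X$. Hence $m(X)\le m(X')+m(X'')\le\kappa^2w$.

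If there is no such subgroup, then $gX$ is stable for all $g\in\SL_w(\RR)$ near the identity, because the covolumes of the subgroups of $X$ form a discrete set. Let $P$ be the Voronoi cell of $X$. Then
\[ m(gX)=\int_P\min_{v\in X}|g(y-v)|^2\,dy. \]
The integrand is uniformly Lipschitz in $g$. For $y$ in the interior of $P$ it equals $|gy|^2$ when $g$ is close enough to the identity. By dominated convergence, the derivative of $m(\exp(tA)X)$ at $t=0$ is $2\int_P\langle Ay,y\rangle\,dy$. This vanishes for all $A$ of trace zero, so the matrix of second moments of $P$ is scalar. Theorem \ref{thm:slicing} now gives $m(X)\le\kappa^2w$.
\end{proof}

Let $M\subset\CC$ be a finite Galois extension of $\QQ$ with group $G$, and let $\Lambda$ be a $G$-lattice with a balanced inner product. For an integer $q\ge4$ put
\[ E(\Lambda,q)=\{t\in\Hom_G(\Lambda,\OO_M^\times): t(v)\equiv1\bmod q\ \text{ for all }v\in\Lambda\}. \]
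This is a congruence subgroup of the units of the torus with character group $\Lambda$. Define $\Log\colon E(\Lambda,q)\to\Lambda_\RR$ by
\[ \log|t(v)|=\langle\Log t,v\rangle. \]
The conjugates of $t(v)$ are the numbers $t(gv)$, so a bound for $\Log t$ bounds all of them. Hence the image of $\Log$ is discrete. If $\Log t=0$, all conjugates of the algebraic integer $(t(v)-1)/q$ have absolute value less than one, so $t(v)=1$. Thus $\Log$ is injective.

\begin{theorem}\label{thm:reg}
There is an absolute constant $q\ge4$, which is a power of $2$, such that for all $M$ and $\Lambda$ as above, every non-zero subgroup of $\Log E(\Lambda,q)$ has covolume at least one in the space it spans.
\end{theorem}

The proof uses an interpolation determinant in the sense of Laurent \cite{Laurent}. The estimate for its divisibility is the usual one in the $p$-adic determinant method \cite{HB}.

\begin{proof}
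Let $q\ge4$ be an integer for which the conclusion fails for some $M$ and $\Lambda$. We show that $q$ is bounded by an absolute constant. Choose a non-zero subgroup $X$ of $\Log E(\Lambda,q)$, of rank $w$ say, for which $s=\covol(X)^{1/w}$ is minimal. Then $s<1$, and $s^{-1}X$ is stable. Let $W$ be the span of $X$, let $\pr$ be the orthogonal projection onto $W$, and put
\[ r=\kappa s\sqrt w,\qquad J=4^w,\qquad a=66\kappa^2,\qquad \gamma=(4a+4)w/r^2. \]

\emph{Choice of units.} Take a maximal subset of the ball of radius $20r$ in $W$ whose points have mutual distance at least $5r$. The balls of radius $5r$ around these points cover the large ball, so there are at least $J$ of them. By Lemma \ref{lem:stable} each point is within $2r$ of $X$. We thus find $t_1,\dots,t_J\in E(\Lambda,q)$ such that the vectors $x_i=\Log t_i$ lie in $X$ and satisfy
\[ |x_i|\le22r,\qquad|x_i-x_j|\ge r\quad(i\ne j). \]

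\emph{Choice of characters.} The quadratic form
\[ Q(z)=|\pr z|^2+\frac1{|G|}\sum_{g\in G}|\pr(gz)|^2 \]
on $\Lambda_\RR$ has trace $2w$. By Lemma \ref{lem:cover} there are $v_1,\dots,v_J\in\Lambda$ with $v_j=\gamma x_j+z_j$ and $Q(z_j)\le8\kappa^2w$. Then $|\pr z_j|$ and the mean over $g$ of $|\pr(gz_j)|$ are both at most $3\kappa\sqrt w$. Since $x_i\in W$ and $|x_i|\le22\kappa\sqrt w$, it follows that
\begin{equation}\label{eq:errors}
|\langle x_i,z_j\rangle|\le aw,\qquad\frac1{|G|}\sum_{g\in G}\max_i|\langle x_i,gz_j\rangle|\le aw.
\end{equation}
Consider the algebraic integer
\[ \Delta=\det\bigl(t_i(v_j)\bigr)_{1\le i,j\le J}\in\OO_M. \]

\emph{The determinant is not zero.} We have
\[ \log|t_i(v_j)|=\frac\gamma2|x_i|^2+\frac\gamma2|x_j|^2-\frac\gamma2|x_i-x_j|^2+\langle x_i,z_j\rangle. \]
For each $i$, divide the $i$th row and the $i$th column by $\exp(\gamma|x_i|^2/2)$. By \eqref{eq:errors}, the diagonal entries of the new matrix have absolute value at least $\exp(-aw)$. The other entries have absolute value at most $\exp(aw-\gamma r^2/2)=\exp(-aw-2w)$. As $J<\exp(2w)$, the matrix is strictly diagonally dominant, and $\Delta\ne0$.

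\emph{The determinant is small.} For $g\in G$ we have $g\Delta=\det(t_i(gv_j))$, and
\[ \log|t_i(gv_j)|=\gamma\langle x_i,gx_j\rangle+\langle x_i,gz_j\rangle\le22^2(4a+4)w+\max_k|\langle x_k,gz_j\rangle|. \]
Expand the determinant, use $J!\le4^{wJ}$, and average over $g$ by means of \eqref{eq:errors}. This gives
\begin{equation}\label{eq:small}
\frac1{|G|}\log|\Nm_{M/\QQ}\Delta|\le a'wJ,\qquad a'=\log4+22^2(4a+4)+a.
\end{equation}

\emph{The determinant is divisible by $q^{wJ/2}$.} Let $u_1,\dots,u_w$ be a basis of $\Log^{-1}(X)$. Multiplying all the $t_i$ by one element of this group changes $\Delta$ by a unit. For the purpose of divisibility we may therefore assume that $t_i=\prod_ku_k^{n_{ik}}$ with all $n_{ik}\ge0$. Write $u_k(v_j)=1+q\beta_{kj}$ with $\beta_{kj}\in\OO_M$. Then
\[ t_i(v_j)=\sum_{\nu\in\ZZ_{\ge0}^w}\Bigl(\prod_k\binom{n_{ik}}{\nu_k}\Bigr)\,q^{|\nu|}\,\Bigl(\prod_k\beta_{kj}^{\nu_k}\Bigr), \]
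where $|\nu|=\sum_k\nu_k$ and the sum is finite. By the Cauchy--Binet formula, $\Delta$ is an $\OO_M$-linear combination of powers $q^{|\nu^{(1)}|+\dots+|\nu^{(J)}|}$ with $\nu^{(1)},\dots,\nu^{(J)}$ distinct. The number of $\nu$ with $|\nu|<w$ is $\binom{2w-1}{w}\le J/2$. So every exponent that occurs is at least $wJ/2$.

Since $\Delta\ne0$, this divisibility and \eqref{eq:small} give $\log q\le2a'$. Any power of $2$ greater than $\exp(2a')$ therefore has the required property.
\end{proof}

\section{The class number of an algebraic torus}\label{sec:class}
\noindent In this section we prove Proposition \ref{prop:key}, whose notation we keep. Until the last paragraph of the proof we assume that $\Lambda\ne0$ and $\Lambda^G=0$. Put $n=[K:\QQ]$ and $d=ne$. Let $T$ be the anisotropic torus over $K$ with character group $\Lambda$, so that $T(K)=\Hom_G(\Lambda,M^\times)$. Its Lie algebra $\lie=\Hom_G(\Lambda,M)$ contains the $\ZZ$-lattice $\lie_0=\Hom_G(\Lambda,\OO_M)$, which has rank $d$.

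Fix an embedding $\overline\QQ\subset\CC$. The Weil restriction of $T$ to $\QQ$ has as character group the $\Gal(\overline\QQ/\QQ)$-lattice $\tilde\Lambda$ of rank $d$ induced from $\Lambda$. By Frobenius reciprocity, elements of $T(K)$ and of $\lie$ are the same as equivariant homomorphisms from $\tilde\Lambda$ to $\overline\QQ^\times$ and to $\overline\QQ$ respectively.

For a place $\ell$ of $\QQ$ put $T_\ell=T(K\otimes\QQ_\ell)$. Let $\mu_\ell$ be the Haar measure on $T_\ell$ attached to the invariant differential form given by a generator of $\bigwedge^d\Hom(\lie_0,\ZZ)$. On the Lie algebra, it gives $\lie_0\otimes\ZZ_\ell$ volume one if $\ell$ is finite, and it gives $\lie_0$ covolume one if $\ell=\infty$. Let $L_\ell$ be the product of the Euler factors of $L(s,\Lambda)$ above $\ell$. The Tamagawa measure on $T(\Ad_K)$ is
\[ \mu=L(1,\Lambda)^{-1}\,\mu_\infty\prod_{\ell<\infty}L_\ell(1,\Lambda)\,\mu_\ell, \]
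and Ono's theorem \cite{Ono} states that
\begin{equation}\label{eq:ono}
\mu\bigl(T(\Ad_K)/T(K)\bigr)=\frac{|H^1(G,\Lambda)|}{|\Sha^1(K,T)|}.
\end{equation}
Here $\Sha^i$ denotes the subgroup of everywhere locally trivial classes in $H^i$. We first estimate the numerator of \eqref{eq:ono} and the normalization of $\mu_\infty$.

\begin{lemma}\label{lem:H1}
We have $|H^1(G,\Lambda)|=|(\Lambda\otimes\QQ/\ZZ)^G|\le2^e$.
\end{lemma}
\begin{proof}
The equality holds because $\Lambda^G=0$. Write $(\Lambda\otimes\QQ/\ZZ)^G=\Lambda'/\Lambda$, and let $P$ be the Voronoi cell of $\Lambda$ for a $G$-invariant inner product. Suppose that $x\in\Lambda'$ lies in the interior of $P$. Then so does $gx$ for every $g\in G$, and $gx-x\in\Lambda$. Hence $gx=x$ for all $g$, and $x=0$. Minkowski's convex body theorem now gives $[\Lambda':\Lambda]\le2^e$.
\end{proof}

\begin{lemma}\label{lem:lie}
If $x_1,\dots,x_d$ is a basis of $\lie_0$ and $v_1,\dots,v_d$ is a basis of $\tilde\Lambda$, then $|\det(x_i(v_j))|\le\rd(M)^d$.
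\end{lemma}
\begin{proof}
Put $H=\Hom(\Lambda,\OO_M)$, so that $H^G=\lie_0$, and let $\mathfrak D$ be the different of $M/K$. The projective $\OO_K$-modules $\mathfrak D^{-1}$ and $\OO_M$ are dual under the trace. So there are $a_i\in\mathfrak D^{-1}$ and $b_i\in\OO_M$ with $x=\sum_ia_i\tr_{M/K}(b_ix)$ for all $x\in M$. By independence of characters, $\sum_ia_i\,g(b_i)$ is $1$ for $g=1$ and $0$ for the other $g\in G$. Every $\varphi\in H$ therefore satisfies $\varphi=\sum_ia_i\sum_gg(b_i\varphi)$. This shows that $\mathfrak DH\subset\OO_M\lie_0$, so that $[H:\OO_M\lie_0]\le(\Nm\mathfrak D)^e$.

Choose a $K$-basis $y_1,\dots,y_e$ of $\lie$ inside $\lie_0$, and let $j$ be the index of $\sum\OO_Ky_i$ in $\lie_0$. Let $\delta\in\OO_M$ be the determinant of the values of the $y_i$ on a basis of $\Lambda$. Since $\OO_M\lie_0\cong\OO_M\otimes_{\OO_K}\lie_0$, we have
\[ |\Nm_{M/\QQ}\delta|=\Bigl[H:\sum\OO_My_i\Bigr]=j^{|G|}\,[H:\OO_M\lie_0]. \]
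Moreover $g\delta=\pm\delta$ for $g\in G$. The determinant of the lemma, formed with a $\ZZ$-basis of $\sum\OO_Ky_i$ in place of the $x_i$, therefore has absolute value $D_K^{e/2}|\Nm_{M/\QQ}\delta|^{1/|G|}$. Dividing by $j$, we obtain
\[ |\det(x_i(v_j))|\le D_K^{e/2}(\Nm\mathfrak D)^{e/|G|}\le\rd(M)^d.\qedhere \]
\end{proof}

Let $q$ be as in Theorem \ref{thm:reg}, put $S'=S\cup\{2\}$, and let $m$ be a positive integer. Define a compact open subgroup $U(m)=\prod_{\ell<\infty}U_\ell$ of the finite adelic points of $T$ by
\[ U_\ell=\begin{cases}\Hom_G\bigl(\Lambda,(\OO_M\otimes\ZZ_\ell)^\times\bigr)&\text{if }\ell\notin S',\\[2pt]
\Hom_G\bigl(\Lambda,1+mqN_S\,\OO_M\otimes\ZZ_\ell\bigr)&\text{if }\ell\in S'.\end{cases} \]
For $\ell\in S'$ the exponential map is an isomorphism from $mqN_S\,\lie_0\otimes\ZZ_\ell$ onto $U_\ell$. Hence $U_\ell$ consists of $m$th powers in $T_\ell$, and $\mu_\ell(U_\ell)=|mqN_S|_\ell^d$. For $\ell\notin S'$ the torus has good reduction above $\ell$, and counting points over the residue fields gives $\mu_\ell(U_\ell)=L_\ell(1,\Lambda)^{-1}$. Let $T_\infty^0$ be the identity component of $T_\infty$, and put
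\[ E=T(K)\cap\bigl(T_\infty^0\times U(m)\bigr). \]

\begin{lemma}\label{lem:infinity}
We have $\mu_\infty(T_\infty^0/E)\ge(C\rd(M))^{-d}$.
\end{lemma}
\begin{proof}
Give $\tilde\Lambda$ a balanced inner product. Let $W_+$ and $W_-$ be the eigenspaces of complex conjugation on $\tilde\Lambda_\RR$, and let $\pr_-$ be the orthogonal projection onto $W_-$. The Lie algebra of $T_\infty$ is the Euclidean space $W_+\oplus iW_-$. The exponential of $x+iy$ is the homomorphism
\[ v\longmapsto\exp\bigl(\langle x,v\rangle+i\langle y,v\rangle\bigr) \]
from $\tilde\Lambda$ to $\CC^\times$. An orthonormal basis of $W_+\oplus iW_-$ is a unitary basis of $\tilde\Lambda\otimes\CC$, and $\tilde\Lambda$ has covolume one. So the Euclidean covolume of $\lie_0$ is the absolute value of the determinant in Lemma \ref{lem:lie}. By that lemma, it is enough to show that $T_\infty^0/E$ has Euclidean volume at least $C^{-d}$.

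The kernel of the exponential is $2\pi i$ times the dual of the lattice $\pr_-\tilde\Lambda$. Hence $T_\infty^0$ is the product of $W_+$ and a compact torus of volume $(2\pi)^k/\covol(\pr_-\tilde\Lambda)$, where $k=\dim W_-$. Lemma \ref{lem:cover}, applied to $\tilde\Lambda$ and $Q(z)=|\pr_-z|^2$, shows that $\pr_-\tilde\Lambda$ has covering radius at most $2\kappa\sqrt k$. Its covolume is at most the volume of a $k$-dimensional ball of that radius, which is at most $C^k$. So the compact torus has volume at least $C^{-d}$.

By the definition of $U(m)$ we have $E\subset E(\tilde\Lambda,q)$, and the projection of $E$ to $W_+$ is the injective map $\Log$. The image spans $W_+$, because $T_\infty^0/E$ has finite volume by \eqref{eq:ono}. The Euclidean volume of $T_\infty^0/E$ is thus the volume of the compact torus times the covolume of $\Log E$, which we take to be one if $W_+=0$. This covolume is at least one by Theorem \ref{thm:reg}.
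\end{proof}

\begin{prop}\label{prop:index}
Let $I(m)$ be the index of $T(K)\cdot(T_\infty^0\times U(m))$ in $T(\Ad_K)$. Then
\[ I(m)\,|\Sha^1(K,T)|\le m^d\exp(CeB). \]
\end{prop}
\begin{proof}
For $\ell\in S'$ we have $L_\ell(1,\Lambda)\ge2^{-d}$, and $2^{|S'|}\le2N_S$. The image of $T_\infty^0\times U(m)$ in $T(\Ad_K)/T(K)$ therefore has measure
\[ \frac{\mu_\infty(T_\infty^0/E)}{L(1,\Lambda)}\prod_{\ell\in S'}L_\ell(1,\Lambda)\,\mu_\ell(U_\ell)\ \ge\ \frac{\bigl(CmN_S^2\rd(M)\bigr)^{-d}}{L(1,\Lambda)}, \]
by Lemma \ref{lem:infinity}. From \eqref{eq:ono} and Lemma \ref{lem:H1} we get
\[ I(m)\,|\Sha^1(K,T)|\le2^e\,L(1,\Lambda)\,\bigl(CmN_S^2\rd(M)\bigr)^d. \]
The irreducible constituents of $\Lambda\otimes\CC$ are non-trivial, and their degrees add up to $e$. Theorem \ref{thm:L} thus gives $L(1,\Lambda)\le\exp(CeB)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
The class number of $T$ divides $I(1)$, so (2) follows from Proposition \ref{prop:index}.

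For (1), put $A=\Lambda\otimes\QQ/\ZZ$. Inflation embeds $H^1(\Gamma_{K,S},A)$ in $H^1(K,A)\cong H^2(K,\Lambda)$. A class $\xi\in H^2(K,\Lambda)$ defines the character
\[ T(\Ad_K)\longrightarrow\QQ/\ZZ,\qquad(t_v)\longmapsto\sum_v\operatorname{inv}_v(t_v\cup\xi_v), \]
which vanishes on $T(K)$ by the reciprocity law. By local duality for tori \cite[I.2.3, I.2.13]{Milne}, this character is zero only if $\xi\in\Sha^2(K,\Lambda)$. By global duality \cite[I.4.20]{Milne}, the group $\Sha^2(K,\Lambda)$ has the same order as $\Sha^1(K,T)$.

Suppose that $\xi$ comes from $H^1(\Gamma_{K,S},A)$ and that $p\xi=0$, and take $m=p$. The character of $\xi$ vanishes on $T_\infty^0$, and on $U_\ell$ for $\ell\in S'$, because these groups consist of $p$th powers. It also vanishes on $U_\ell$ for $\ell\notin S'$. Indeed, for $v$ above such an $\ell$ the class $\xi_v$ is unramified, so the cup product comes from $H^2(\Gal(K_v^{ur}/K_v),\OO_{K_v^{ur}}^\times)=0$. Proposition \ref{prop:index} now gives
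\[ |H^1(\Gamma_{K,S},A)[p]|\le I(p)\,|\Sha^1(K,T)|\le p^d\exp(CeB). \]
The exact sequence $0\to\Lambda/p\Lambda\to A\xrightarrow{p}A\to0$ shows that $H^1(\Gamma_{K,S},\Lambda/p\Lambda)$ maps to this group with kernel $A^G/pA^G$. The kernel has order at most $2^e$ by Lemma \ref{lem:H1}. Since $d=ne\le CeB$, this proves (1) when $\Lambda^G=0$.

Finally let $\Lambda$ be arbitrary. It is an extension of the lattice $\Lambda/\Lambda^G$, which has no non-zero invariants, by the trivial lattice $\Lambda^G$. So it remains to treat $\Lambda=\ZZ$. By class field theory,
\[ \dim H^1(\Gamma_{K,S},\FF_p)\le\log_2h_K+n+\sum_{v\mid N_S}\dim\bigl(\OO_v^\times\otimes\FF_p\bigr)\le\log_2h_K+n(|S|+2), \]
and this is at most $CB$ by \eqref{eq:minkowski}.
\end{proof}

\end{document}
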